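# Stability of the Kerr wave map for all spins, uniformly up to and including extremality

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ernst potential of Kerr is a stationary wave map into the hyperbolic plane. Ionescu and Klainerman conjectured that it is asymptotically stable under admissible axisymmetric perturbations whenever $|a|<M$. Stogin proved this for $|a|\ll M$. We prove the conjecture and extend it to the extremal case $|a|=M$. The smallness threshold and all constants are independent of $a\in[-M,M]$.

## 1. Introduction

Normalize $M=1$ and let $|a|\le1$. Put $s=\sin\theta$, $z=\cos\theta$, $r_+=1+\sqrt{1-a^2}$, and
$$\Delta=r^2-2r+a^2,\qquad \rho^2=r^2+a^2,\qquad \Sigma=r^2+a^2z^2,\qquad \Pi=\rho^4-a^2s^2\Delta .$$
On the Kerr metric $g$, the pair
$$A=\Pi s^2/\Sigma,\qquad B=-2a(3z-z^3)-2a^3s^4z/\Sigma$$
solves the wave map system
$$X\Box_gX=\partial^iX\partial_iX-\partial^iY\partial_iY,\qquad X\Box_gY=2\partial^iX\partial_iY. \tag{1}$$
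We study solutions of the form
$$X=Ae^{\phi},\qquad Y=B+A\psi .$$
Following [IK], we call $(\phi,\psi)$ *admissible* if both functions are smooth and axisymmetric and $\psi$ vanishes on the axis. These are the perturbations preserving angular momentum considered in [S].

### Previous results

Ionescu and Klainerman [IK] conjectured that $(A,B)$ is asymptotically stable under admissible perturbations for all $|a|<1$. They found a positive energy for the linearized system for $|a|\le1$, and proved linear Morawetz and $r^p$ estimates for $|a|\ll1$. Stogin [S] proved nonlinear stability for $|a|\ll1$. To my knowledge this is the best previous result on the conjecture.

Hintz [H1] and Szeftel [Sz] have since proved stability of subextremal Kerr for the Einstein equations. Those theorems concern a different system and exclude $|a|=1$. The general framework [H2] is also subextremal, assumes mode stability, and does not treat (1).

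On extremal Kerr, Aretakis [A1] and Giorgi–Wan [GW] proved decay estimates for linear axisymmetric scalar waves, and Dain–Gentile de Austria [DG] proved bounds for linear axisymmetric gravitational perturbations. Global existence for semilinear waves on extremal Reissner–Nordström is due to Angelopoulos–Aretakis–Gajic [AAG], with a second proof by Angelopoulos–Unger [AU].

### The new result

Fix a smooth function $h(r)$ with $0\le h\le 2r$, equal to $2r$ for $r\le2.1$ and to $0$ for $r\ge2.2$. Let $t=t_{BL}+\int_3^r h/\Delta$, where $t_{BL}$ is Boyer–Lindquist time. As in [IK, S], the level sets of $t$ are spacelike, cross the future horizon, and end at spatial infinity.

Introduce an auxiliary azimuthal angle $\varphi$ and set
$$U=(\phi,\Psi),\qquad \Psi=e^{2i\varphi}\psi .$$
Then $(\phi,\psi)$ is admissible exactly when $U$ is smooth in $(t,r)$ and on $\mathbb S^2$. We call such $U$ admissible and regard it as valued in $\mathbb R\times\mathbb C=\mathbb R^3$.

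Let $\Omega_i$ be the rotation fields of the unit sphere and $\nabla$ its gradient. Put
$$y=r-1,\qquad \mu=y/r,\qquad L=\partial_t+\Delta\rho^{-2}\partial_r,\qquad \mathcal Z=\{\partial_t,\ \mu\partial_r,\ \Omega_1,\Omega_2,\Omega_3\}.$$
For fields, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ denote the **norm and inner product of $L^2(\mathbb S^2)$** at fixed $(t,r)$. Write $|U|_k^2=\sum|\Gamma U|^2$, summed over words $\Gamma$ of length at most $k$ in $\mathcal Z$. With $\mathcal T=[2.2,4]$ and all integrals restricted to $r\ge r_+$, define
$$\mathcal E^k=\int\big(|U|_{k+1}^2+r^2|\partial_tU|_k^2+r^2|\mu\partial_rU|_k^2\big)\,dr,$$
$$E^k_{p,q}=\int r^p\big(|U|_{k+1}^2+|rLU|_k^2+\mu^q|\partial_rU|_k^2\big)\,dr,$$
$$\mathcal B^k_{p,q}=\int_{\mathcal T^c}r^{p-1}\Big(\mu^{q-1}\big(|U|_{k+1}^2+|rLU|_k^2\big)+\mu^{\delta-1}|\partial_tU|_k^2\Big)dr+\int_{\mathcal T}|U|_k^2\,dr .$$
The spaces $H^k$ and the $L^2$ norm $\|\cdot\|$ are those of $[r_+,\infty)\times\mathbb S^2$ with the product metric.

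**Theorem.** *Let $N\ge11$ and $0<\delta\le1/10$. There are $\varepsilon_0,C>0$, depending only on $N$ and $\delta$, with the following property. Let $|a|\le1$, and let $(U,\partial_tU)|_{t=0}=(U_0,U_1)$ be admissible data with*
$$\varepsilon:=\|r^{1-\delta/2}U_0\|_{H^{N+1}}+\|rU_1\|_{H^N}+\|r^{2-\delta/2}(U_1+\Delta\rho^{-2}\partial_rU_0)\|_{H^N}\le\varepsilon_0 .$$
*Then (1) has a unique admissible solution, smooth on $\{t\ge0,\ r\ge r_+\}$. It satisfies:*

1. $\mathcal E^N(t)+E^N_{2-\delta,2-\delta}(t)\le C\varepsilon^2$.
2. *For $\delta\le p\le2-\delta$,*
$$E^{N-7}_{p,2-p}(t)+\int_t^\infty\mathcal B^{N-7}_{p,2-p}\le C\varepsilon^2(1+t)^{p-2+\delta}.$$
3. *For every word $\Gamma$ of length at most $N-9$,*
$$\|\Gamma U(t,r)\|_{L^\infty(\mathbb S^2)}\le C\varepsilon\min\big\{(1+t)^{-1/2+\delta},\ \mu^{-1/2}(1+t+r)^{-1+\delta}\big\}.$$

For $|a|<1$ we have $\mu\ge\frac12\sqrt{1-a^2}$, so the norms are nondegenerate. The theorem therefore proves the Ionescu–Klainerman conjecture, with the radial weights and energy decay rates that [S] obtains for small $a$. The case $|a|=1$ and the uniformity in $a$ go beyond the conjecture. At $|a|=1$ we claim no decay of $\partial_rU$ on the horizon; such decay fails already for linear scalar waves [A2].

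### Method and credit

The proofs in [IK, S] perturb a Morawetz multiplier from $a=0$. We use a multiplier that works for every $a$ up to a zeroth-order error, and remove the error by excluding real resonances. That strategy is familiar from local energy decay theory; see [MST].

We use the positive Lagrangian of [IK] and the multiplier ansatz of [S]. At infinity we use the $r^p$ method [DR2] in the spacelike form of [IK, S]. The horizon estimate combines the red-shift argument [DR1] with Aretakis's weighted hierarchy. As in [AAG, AU], one top-order energy is allowed to grow.

We take for granted the local theory of wave systems with scalar principal part: existence, uniqueness, finite propagation speed, the $C^1$ continuation criterion, and the linear Dirichlet problem. The horizon is an outflow boundary, so one solves slightly beyond it and restricts. We also use interior elliptic estimates and the analyticity of solutions of elliptic systems with analytic coefficients [MN].

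Implicit constants depend only on $N$ and $\delta$. Unless stated otherwise, fields are smooth and have bounded spatial support on compact time intervals.

## 2. Removing the singularity on the axis

Let $m=(\Pi-h^2)/\Delta$. Then $m\approx r^2$, and $m=\Sigma+2r$ for $r\le2.1$. On axisymmetric functions, $\Sigma\Box_g$ equals
$$P_0=-m\partial_t^2+2h\partial_t\partial_r+h'\partial_t+\partial_r\Delta\partial_r+\Delta_{\mathbb S^2}.$$
Let $\mathcal O^j$ denote the time-independent coefficients $c$ with $(r\partial_r)^i\Omega^\alpha c=O(r^j)$ for all $i,\alpha$, uniformly in $a$.

The group $O(2)$ acts orthogonally on fields by
$$U\mapsto\big(\phi(\varphi+\varphi_0),\,e^{-2i\varphi_0}\Psi(\varphi+\varphi_0)\big),\qquad U\mapsto\big(\phi(-\varphi),\,\overline{\Psi(-\varphi)}\big).$$
Its smooth fixed points are the admissible fields.

**Lemma 1.** *For admissible fields, (1) is equivalent to a smooth $O(2)$-equivariant system $PU=\mathcal N(U)$ with the following properties.*

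**(a)** *We have*
$$P=-m\partial_t^2+2h\partial_tD+h'\partial_t+D\Delta D-\mathcal L,\qquad D=\partial_r+K,$$
*where $K\in\mathcal O^{-5}$ is a skew matrix and $\mathcal L=-\Delta_{\mathbb S^2}+\mathcal O^{-2}\Omega+\mathcal O^{-1}$ is symmetric on $L^2(\mathbb S^2)$. The coefficients of $K$ and $\mathcal L$ are analytic, also in $a$, and do not depend on $h$.*

**(b)** *$Q:=\langle\mathcal LU,U\rangle\ge0$ for admissible $U$.*

**(c)** *$\mathcal N$ is a sum of bilinear terms whose coefficients are smooth in $\phi$ and have bounded $\mathcal Z$-derivatives for bounded $\phi$. For $r\le4$ the terms have the form $\mathcal Z^{\le1}U\cdot\mathcal Z^{\le1}U$ or $h\,\partial_tU\cdot\partial_rU$. For $r\ge4$ they have the form $\mathfrak g\cdot\mathfrak b$, where*
$$\mathfrak g=(\mathcal Z^{\le1}U,\ rLU),\qquad \mathfrak b=(\mathcal Z^{\le1}U,\ r\partial_tU,\ r\partial_rU).$$

*Proof.* For covectors write
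$$\xi\cdot\eta=-m\xi_t\eta_t+h(\xi_t\eta_r+\xi_r\eta_t)+\Delta\xi_r\eta_r+\xi_\theta\eta_\theta,$$
and let $\operatorname{div}$ be the corresponding divergence, so that $P_0=\operatorname{div}d$. Put $\alpha=dA/A$, $\beta=dB/A$ and $\eta=d\psi+\alpha\psi$. The background equations say that $\operatorname{div}\alpha=-\beta\cdot\beta$ and $\operatorname{div}\beta=\alpha\cdot\beta$. Since $dY=A(\beta+\eta)$, system (1) becomes
$$\begin{aligned}
P_0\phi+2\beta\cdot\eta-2(\beta\cdot\beta)\phi&=(1-2\phi-e^{-2\phi})\,\beta\cdot\beta+2(1-e^{-2\phi})\,\beta\cdot\eta-e^{-2\phi}\,\eta\cdot\eta,\\
P_0\psi-(\alpha\cdot\alpha+\beta\cdot\beta)\psi-2\beta\cdot d\phi&=2\,d\phi\cdot\eta .
\end{aligned}\tag{2}$$

Differentiating $A=s^2(\rho^2+2ra^2s^2/\Sigma)$ and $B$ gives
$$\alpha_r=2/r+\mathcal O^{-3},\qquad \alpha_\theta=2\cot\theta+sc_1,\qquad \beta_\theta=sc_2,\qquad \beta_r=s^2c_3,$$
with $c_1\in\mathcal O^{-3}$, $c_2\in\mathcal O^{-2}$, $c_3\in\mathcal O^{-5}$ rational in $(r,z)$. Hence $\alpha\cdot\alpha-4s^{-2}\in\mathcal O^{-1}$.

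The function $\zeta=se^{i\varphi}$ is smooth on the sphere. The fields $\Omega_\pm=e^{\pm i\varphi}(\partial_\theta\pm i\cot\theta\,\partial_\varphi)$ are complex combinations of the $\Omega_i$. For admissible $U$,
$$e^{2i\varphi}(P_0-4s^{-2})\psi=P_0\Psi,\qquad e^{i\varphi}\phi_\theta=\Omega_+\phi,$$
$$e^{2i\varphi}\eta_t=H_t:=\partial_t\Psi,\qquad e^{2i\varphi}\eta_r=H_r:=\partial_r\Psi+\alpha_r\Psi,\qquad e^{i\varphi}\eta_\theta=H_\theta:=\Omega_-\Psi+c_1\bar\zeta\Psi .$$
Multiply the second equation of (2) by $e^{2i\varphi}$ and substitute
$$\beta\cdot\eta=\operatorname{Re}\big[c_3\bar\zeta^2(hH_t+\Delta H_r)+c_2\bar\zeta H_\theta\big],\qquad e^{2i\varphi}\beta\cdot d\phi=c_3\zeta^2(h\phi_t+\Delta\phi_r)+c_2\zeta\Omega_+\phi .$$
Also substitute $e^{2i\varphi}\phi_\theta\eta_\theta=(\Omega_+\phi)H_\theta$, and $\eta_i\eta_j=\operatorname{Re}(H_i\bar H_j)$ in $\eta\cdot\eta$. The resulting system has smooth coefficients, makes sense for all $U$, and is equivariant. Its linear part has the form in (a), apart from the symmetry of $\mathcal L$, with
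$$KU=c_3\big(\operatorname{Re}(\bar\zeta^2\Psi),\,-\zeta^2\phi\big).$$

Using $\operatorname{div}\beta=\alpha\cdot\beta$, one checks that the left side of (2) is the Euler–Lagrange operator of the Lagrangian of [IK],
$$(d\phi+\beta\psi)^2+(d\psi-\beta\phi)^2+(\alpha\psi-\beta\phi)^2 .$$
So on admissible fields $\mathcal L$ is the symmetric operator with quadratic form
$$Q=\int_{\mathbb S^2}(\phi_\theta+\beta_\theta\psi)^2+(\psi_\theta-\beta_\theta\phi)^2+(\alpha_\theta\psi-\beta_\theta\phi)^2+\Delta(\alpha_r\psi-\beta_r\phi)^2 .$$
This proves (b). The adjoint $\mathcal L^*$ is equivariant, so it preserves admissible fields and agrees with $\mathcal L$ on them. Replacing $\mathcal L$ by $\frac12(\mathcal L+\mathcal L^*)$ completes (a).

For $r\le4$, (c) holds because $\nu:=\Delta/y^2=1-(1-a^2)/y^2$ lies in $[0,1]$ and has bounded $\mathcal Z$-derivatives. For $r\ge4$, put $\partial_x=\Delta\rho^{-2}\partial_r$ and use
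$$-m\xi_t\eta_t+\Delta\xi_r\eta_r=-\rho^4\Delta^{-1}\big(\xi(L)\eta_t-\xi_x\,\eta(L)\big)+a^2s^2\xi_t\eta_t.\qquad\blacksquare$$

By equivariance and uniqueness, admissibility propagates from the data. With $\dot Q=\langle[D,\mathcal L]U,U\rangle$, part (a) gives
$$|\nabla U|^2\le2Q+Cr^{-1}|U|^2,\qquad |\dot Q|\lesssim r^{-3}|\nabla U||U|+r^{-2}|U|^2. \tag{3}$$

## 3. Multiplier estimates

Throughout, $p,q\in[\delta,2-\delta]$. For a function $g(t,r)\ge0$ on a time interval $[t_1,t_2]$, define
$$\mathcal S_{p,q}(g)=\inf\left\{\iint r^{p-1}\mu^{q-1}g_1^2+\Big(\int\Big(\int\mu^qg_2^2\,dr\Big)^{1/2}dt\Big)^2+\iint\mu^{1-\delta}g_2^2\right\}.$$
The infimum is over $g_1,g_2\ge0$ with $g\le g_1+g_2$, $g_1=0$ on $\mathcal T$, and $g_2=0$ for $r>4$.

Write $U_t=\partial_tU$ and
$$\Upsilon=hU_t+\Delta DU,\qquad e=\langle mU_t,U_t\rangle+\Delta|DU|^2+Q,$$
$$\mathcal G=-\langle mU_t,U_t\rangle+2h\langle U_t,DU\rangle+\Delta|DU|^2 .$$
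Let $\dot{\mathcal G}$ be $\mathcal G$ with $m,h,\Delta$ replaced by their $r$-derivatives. Since $K$ is skew and $\mathcal L$ is symmetric, the product rule gives, for functions $\xi_0,\xi_1,\ell$ of $r$,
$$\partial_tJ-\partial_r\Phi+\mathcal K=-\langle PU,\ 2\xi_0U_t+2\xi_1DU+\ell U\rangle, \tag{4}$$
where
$$\begin{aligned}
J&=\xi_0e+\langle mU_t-hDU,\ 2\xi_1DU+\ell U\rangle+\tfrac12h\ell'|U|^2,\\
\Phi&=\langle\Upsilon,\ 2\xi_0U_t+\ell U\rangle+\xi_1(e-2Q)-\tfrac12\Delta\ell'|U|^2,\\
\mathcal K&=2\xi_0'\langle\Upsilon,U_t\rangle+\xi_1'(e-2Q)-\xi_1(\dot{\mathcal G}+\dot Q)+\ell(\mathcal G+Q)-\tfrac12(\Delta\ell')'|U|^2 .
\end{aligned}$$
Since $(r-r_+)^2\le\Delta$, Hardy's inequality gives
$$\int|U|^2dr\le4\int\Delta|DU|^2dr. \tag{5}$$

**Lemma 2 (horizon).** *There is $d>0$, independent of $a$, with $r_1:=r_++3d\le2.1$ and the following property. Let $W$ be defined for $r_+\le r\le r_1$ and vanish at $r_1$. Let $0\le\gamma(r)\le2N$. Set either*

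- *$F=PW+\gamma yDW$, if $W$ is admissible, or*
- *$F=(P-C_0)W+\gamma yDW$, where $C_0$ is fixed so that $\mathcal L+C_0\ge0$ on all fields.*

*Then there is a quadratic functional $\mathcal I_H\approx E^0_{p,q}[W]$ with*
$$\frac{d}{dt}\mathcal I_H+c\,\mathcal B^0_{p,q}[W]\le C\int|F|\big(|W_t|+y^q|DW|\big)\,dr. \tag{6}$$
*Consequently,*
$$\sup_{[t_1,t_2]}E^0_{p,q}[W]+\int_{t_1}^{t_2}\mathcal B^0_{p,q}[W]\lesssim E^0_{p,q}[W](t_1)+\mathcal S_{p,q}(|F|). \tag{7}$$

*Proof.* In the second case replace $\mathcal L$ by $\mathcal L+C_0$, so that $Q\ge0$ in both cases. In (4) take
$$\xi_0=C_1+\sigma\big(y^\delta-(r_+-1)^\delta\big),\qquad \xi_1=-y^q,\qquad \ell=0,\qquad 3d=\sigma^{-1/\delta},$$
with $\sigma$ large. Then $C_1\le\xi_0\le C_1+1$, and
$$J=\xi_0e+2y^q\big(h|DW|^2-\langle mW_t,DW\rangle\big).$$
For $C_1$ large, independently of $\sigma$, (3) and (5) show that $\mathcal I_H:=\int J\approx E^0_{p,q}$. The boundary terms have the good sign:
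$$\Phi(r_+)=2h\xi_0|W_t|^2+y^q\big(Q-\langle mW_t,W_t\rangle\big)\ge0,\qquad -\Phi(r_1)=y^q\Delta|DW|^2\ge0 .$$

Put $\mathsf a=y^{(\delta-1)/2}|W_t|$ and $\mathsf b=y^{(q+1)/2}|DW|$. The coefficient of $|DW|^2$ in $\mathcal K$ is
$$2y^{q+1}-qy^{q-1}\Delta\ge\delta y^{q+1}.$$
Moved to the left of (4), the $\gamma$-term contributes $2\gamma\mathsf b^2-2\gamma y\xi_0\langle DW,W_t\rangle$.

All coefficients of $\langle W_t,DW\rangle$ are $O(y^q+y)$ uniformly in $\sigma$, because
$$\sigma y^{\delta-1}\Delta\le2\sigma y^\delta(r-r_+)\le2\sigma(r-r_+)^\delta y\le2y .$$
Also $y^q+y\lesssim y^{(q+\delta)/2}$ and $y^{q-1}\lesssim y^{\delta-1}$. So the total bulk term is at least
$$(\sigma\delta-C)\mathsf a^2+\delta\mathsf b^2-C\mathsf a\mathsf b+\delta y^{q-1}Q-y^q|\dot Q|,$$
with $C$ independent of $\sigma$.

Integrating $\partial_r(y^q|W|^2)$ and using $W(r_1)=0$ gives
$$\int y^{q-1}|W|^2+\sup_r y^q|W|^2\lesssim\int\mathsf b^2 .$$
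By (3), for every $\epsilon>0$,
$$\int y^q|\dot Q|\le\epsilon\int y^{q-1}|\nabla W|^2+C_\epsilon\, d\int\mathsf b^2 .$$
Choose $\epsilon$ small and then $\sigma$ large. Together with (3), this proves (6). Cauchy–Schwarz and $y^{1-\delta}\lesssim y^{q-1}$ give (7). $\blacksquare$

Put $v=\Delta/\rho^4$. For $r\ge4$ define $x$ by $dx/dr=\rho^2/\Delta$ and $x(4)=4$. Then $x\approx r$, $L=\partial_t+\partial_x$, and $-xv_x/v\to2$ as $r\to\infty$, uniformly in $a$. For $w=\rho W$ set
$$\mathsf g=-(1-a^2s^2v)w_{tt}+w_{xx}+v\Delta_{\mathbb S^2}w=\Delta\rho^{-3}P_0W+\rho_{xx}W .$$
Lemma 1(a) gives
$$|\mathsf g|\lesssim r^{-1}|PW|+r^{-2}|W|_1. \tag{8}$$

**Lemma 3 (infinity).** *There is $R\ge5$, independent of $a$, with the following property. Let $W$ be any field on $r\ge R$ that vanishes at $R$, and let $F=PW$. Then there is a quadratic functional $\mathcal I_\infty\approx E^0_{p,q}[W]$ with*
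$$\frac d{dt}\mathcal I_\infty+c\,\mathcal B^0_{p,q}[W]\le C\int r^{p-1}|F|^2dr. \tag{9}$$
*In particular (7) holds. If $p\ge1$, then $\sup\mathcal E^0[W]$ is bounded by a constant times the sum of $\mathcal E^0[W](t_1)$ and the right side of (7).*

*Proof.* Let $b=a^2s^2v$ and $e_0=(1-b)w_t^2+w_x^2+v(\nabla w)^2$. Integration by parts over $x$ and $\mathbb S^2$ gives three relations:
$$\begin{aligned}
&\frac d{dt}\int x^p\big[(Lw)^2+v(\nabla w)^2-b(w_t^2+2w_tw_x)\big]\\
&\qquad+\int\big[px^{p-1}(Lw)^2-(x^pv)_x\big((\nabla w)^2+a^2s^2w_t^2\big)\big]\le-2\int x^p\,\mathsf g\,Lw,\\[2pt]
&\frac d{dt}\int x^{p-2}e_0+(2-p)\int x^{p-3}\big[w_t^2+w_x^2-(Lw)^2\big]=-2\int x^{p-2}\,\mathsf g\,w_t,\\[2pt]
&\frac d{dt}\int x^{p-2}w^2+(2-p)\int x^{p-3}w^2=2\int x^{p-2}w\,Lw .
\end{aligned}$$
In the first we dropped the nonnegative boundary term $x^p(Lw)^2$. For $R$ large, $-(x^pv)_x\ge\frac\delta2x^{p-1}v$.

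Add the first relation, a large fixed multiple of the second, and $\delta^2/4$ times the third. For $R$ large the resulting energy is comparable to $E^0_{p,q}$ and the bulk controls $\mathcal B^0_{p,q}$, with constants independent of $R$. After Cauchy–Schwarz, the source contributes
$$C\int x^{p+1}\mathsf g^2\lesssim\int r^{p-1}|F|^2dr+R^{-2}\mathcal B^0_{p,q},$$
by (8). This proves (9).

For the last claim, note that $\mathcal E^0\lesssim\int e_0+E^0_{p,q}$ and $\int e_0\lesssim \mathcal E^0$, while
$$\frac d{dt}\int e_0=-2\int\mathsf g\,w_t\lesssim\|F\|^2+\mathcal B^0_{1,q}.\qquad\blacksquare$$

Fix cutoffs as follows. Let $\chi_H=1$ for $r\le r_++d$ and $\chi_H=0$ for $r\ge r_++2d$. Let $\chi_\infty=0$ for $r\le R+1$ and $\chi_\infty=1$ for $r\ge R+2$. Put $I=[r_++d,R+2]$.

We have $v'=-2\mathsf c/\rho^6$, where
$$\mathsf c=r^3-3r^2+a^2r+a^2=y(r^2-2r-1)-(1-a^2)(r+1).$$
On $[r_+,2.2]$ we have $\mathsf c\le-y/2$, and for $r\ge2.2$ we have $\mathsf c'\gtrsim r^2$. So $\mathsf c$ has exactly one zero $r_0>r_+$, and $r_0\in[1+\sqrt2,3]$. With $f=1-r_0/r$, it follows that
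$$-f\rho^2v'\gtrsim f^2\mu/r, \tag{10}$$
uniformly in $a$. Define
$$\mathcal B^\sharp_{p,q}=\mathcal B^0_{p,q}+\int_{\mathcal T}\big(|\partial_rU|^2+f^2|U|_1^2\big)\,dr .$$

**Lemma 4.** *Let $U$ be admissible and $F=PU$. Suppose that $p=q=1$, or that $F$ is supported in $r\in I$. There is a quadratic functional $\mathcal I\approx\int e\,dr+E^0_{p,q}$, with time-independent coefficients, such that*
$$\frac d{dt}\mathcal I+c\,\mathcal B^\sharp_{p,q}\le C\Big(\|\mu^{1/2}r^{-1}U\|^2+\|F\|^2+\int_{\mathcal T}|F||U_t|\,dr\Big). \tag{11}$$

*Proof.* In (4) take
$$\xi_0=C_2+fh\rho^{-2},\qquad \xi_1=f\Delta\rho^{-2},\qquad \ell=v(f\rho^2)'-\epsilon f^2v .$$
On substituting $DU=(\Upsilon-hU_t)/\Delta$, the terms containing $h$ cancel, and
$$\begin{aligned}\mathcal K={}&\epsilon f^2|U_t|^2+(2f'\rho^2-\epsilon f^2)\rho^{-4}|\Upsilon|^2-(f\rho^2v'+\epsilon f^2v)\big(Q+a^2|sU_t|^2\big)\\&-\xi_1\dot Q-\tfrac12(\Delta\ell')'|U|^2 .\end{aligned}$$
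Here $f'\rho^2\ge r_0$ and $v\le\mu^2r^{-2}$. Also $(\Delta\ell')'=O(\mu r^{-2})$, because $\Delta\le y^2$, $\Delta'=2y$ and $\ell=2/r+\mathcal O^{-2}$. For small $\epsilon$, Lemma 1(b), (3) and (10) give
$$\mathcal K\ge c\big(\rho^{-4}|\Upsilon|^2+f^2|U_t|^2+f^2\mu r^{-1}|\nabla U|^2\big)-C\mu r^{-2}|U|^2. \tag{12}$$
The term $\xi_1\dot Q$ can be absorbed near $r_0$ because $\xi_1$ contains the factor $f$.

For $C_2$ large, (5) gives $\int J\approx\int e$, and $\Phi(r_+)=2h\xi_0|U_t|^2\ge0$. Set
$$\mathcal I=\int J\,dr+\epsilon'\big(\mathcal I_H[\chi_HU]+\mathcal I_\infty[\chi_\infty U]\big).$$
The cutoff commutators contribute at most $C\epsilon'\int_{I\setminus\mathcal T}|U|_1^2$ through (6) and (9). For small $\epsilon'$, (12) absorbs this up to the first error in (11). The three bulk terms together with that error control $\mathcal B^\sharp_{p,q}$.

Under either hypothesis, the source terms are bounded by
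$$C\|F\|^2+C\int|F|\big(|U_t|+\mu|DU|+|U|\big)\,dr .$$
Cauchy–Schwarz bounds this by a small multiple of $\mathcal B^\sharp_{p,q}$ plus the last two terms of (11). $\blacksquare$

## 4. Absence of real resonances

In this section we complexify the target $\mathbb R^3$. Inner products are linear in the first slot. We begin with a Rellich-type lemma, proved by the monotonicity method of Kato [K] and Agmon [Ag].

**Lemma 5.** *Let $\omega\in\mathbb R\setminus\{0\}$. Suppose $w$ is smooth for large $x$, that $|w|^2+|w_x|^2$ is integrable at infinity, and that*
$$|w_{xx}+\omega^2w+v\Delta_{\mathbb S^2}w|\le Cx^{-2}\big(|w|+|w_x|+v^{1/2}|\nabla w|\big).$$
*Then $w=0$ for large $x$.*

*Proof.* Primes denote $\partial_x$, and constants may depend on $\omega$. Let $\Theta=|w'|^2+\omega^2|w|^2-v|\nabla w|^2$. Since $-xv'/v\to2$, the hypothesis gives $(x\Theta)'\ge0$ for large $x$. If $\Theta$ were positive at such a point, then $|w'|^2+\omega^2|w|^2\ge c/x$ from there on, contradicting integrability. So $\Theta\le0$ for large $x$.

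For $k\ge1$ put $w_k=e^{2k\sqrt x}w$. Then
$$w_k''-2kx^{-1/2}w_k'+(\omega^2+k^2/x)w_k+v\Delta_{\mathbb S^2}w_k=\mathsf r_k,$$
$$|\mathsf r_k|\le Ckx^{-3/2}|w_k|+Cx^{-2}\big(|w_k'|+v^{1/2}|\nabla w_k|\big).$$
Let $\Theta_k=|w_k'|^2+(\omega^2+k^2/x-x^{-3/4})|w_k|^2-v|\nabla w_k|^2$. We compute
$$\begin{aligned}
x^{-1/2}(x^{3/2}\Theta_k)'={}&\big(\tfrac32+4k\sqrt x\big)|w_k'|^2+\Big(\tfrac32\omega^2+\frac{k^2}{2x}-\tfrac34x^{-3/4}\Big)|w_k|^2\\
&-\big(xv'+\tfrac32v\big)|\nabla w_k|^2+2x\operatorname{Re}\langle\mathsf r_k-x^{-3/4}w_k,\,w_k'\rangle .
\end{aligned}$$
The two largest errors satisfy
$$2x^{1/4}|w_k||w_k'|\le k\sqrt x\,|w_k'|^2+k^{-1}|w_k|^2,\qquad Ckx^{-1/2}|w_k||w_k'|\le\frac{k^2}{2x}|w_k|^2+C^2|w_k'|^2 .$$
Hence there are $x_1,k_1$ such that $x^{3/2}\Theta_k$ is nondecreasing on $x\ge x_1$ for every $k\ge k_1$.

Now
$$e^{-4k\sqrt x}\Theta_k=\Theta+kx^{-1/2}(|w|^2)'+(2k^2/x-x^{-3/4})|w|^2 .$$
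Suppose $w(x_2)\ne0$ for some $x_2\ge x_1$. For some large $k$ this expression is positive at $x_2$, and therefore for all $x\ge x_2$. Its first and last terms are nonpositive for large $x$. So $(|w|^2)'>0$ for all large $x$, again contradicting integrability. $\blacksquare$

Define $P_\lambda$ by $P(e^{\lambda t}u)=e^{\lambda t}P_\lambda u$.

**Proposition 6.** *There are $\lambda_0,C>0$ such that*
$$\|u\|\le C\|P_\lambda u\|$$
*for all $|a|\le1$, all $0<\operatorname{Re}\lambda\le\lambda_0$, and all complexified admissible $u$ of bounded support.*

*Proof.* Apply (11) with $p=q=1$ to the real and imaginary parts of $e^{\lambda t}u$ and add. The derivative term becomes $2(\operatorname{Re}\lambda)\mathcal I\ge0$. Writing $\mathcal B$ for the bulk $\mathcal B^\sharp_{1,1}$ at $t=0$, we get
$$\|u\|^2\le\mathcal B\lesssim\|\mu^{1/2}r^{-1}u\|^2+\|P_\lambda u\|^2+|\lambda|\,\|P_\lambda u\|\,\|u\|. \tag{13}$$
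Integrating by parts against $r-r_0$, with a cutoff, gives
$$\int_{\mathcal T}|u|^2\lesssim\int_{\mathcal T}|fu|\big(|\partial_ru|+|u|\big).$$
Since $\mathcal B$ controls $\|f\lambda u\|^2$, it follows that
$$|\lambda|\,\|u\|^2\lesssim\mathcal B. \tag{14}$$

*A limiting mode.* If the proposition fails, there are $a_j,\lambda_j,u_j$ with $\operatorname{Re}\lambda_j\to0^+$, $\|u_j\|=1$ and $\|P_{\lambda_j}u_j\|\to0$. By (13) and (14), $\lambda_j$ is bounded. So $\mathcal B[u_j]$ is bounded, and $\|\mu^{1/2}r^{-1}u_j\|\ge c>0$ for large $j$. Passing to a subsequence, assume $a_j\to a$ and $\lambda_j\to i\omega$.

The $u_j$ are bounded in $H^1$ on compact subsets of $\{r>r_+,\ r\ne r_0\}$, where $r_+$ and $r_0$ refer to the limit $a$. Moreover,
$$\mu|u_j|^2(r)\le2\int_r^\infty\mu|u_j||\partial_ru_j|\le C .$$
So the mass of $\mu^{1/2}r^{-1}u_j$ cannot concentrate at $r_+$ or $r_0$, or escape to infinity. By Rellich's compactness theorem, a subsequence converges to some $u\neq0$ with $P_{i\omega}u=0$ on $r>r_+$.

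By ellipticity $u$ is smooth there. It is admissible, and lower semicontinuity gives
$$u,\ \mu\partial_ru\in L^2,\qquad r(i\omega+\partial_x)u\in L^2(r\ge4). \tag{15}$$
In particular $y|Du||u|$ is integrable near $r_+$. Since $\Delta\le2y(r-r_+)$, we conclude that
$$\Delta|Du||u|\to0\quad\text{along a sequence } r\downarrow r_+. \tag{16}$$

*The case $\omega=0$.* The function $n(r)=\Delta\operatorname{Re}\langle Du,u\rangle$ satisfies $n'=\Delta|Du|^2+Q\ge0$. By (16) it tends to zero along a sequence at the horizon. By (15), $n/r$ is integrable at infinity, so $n$ also tends to zero along a sequence there. Thus $n\equiv0$ and $Du=0$. Then $|u|$ is constant, and $u\in L^2$ forces $u=0$.

*The case $\omega\ne0$.* The equation and the symmetry of $\mathcal L$ show that
$$\mathsf j=\omega h|u|^2+\Delta\operatorname{Im}\langle Du,u\rangle$$
is independent of $r$. By (16), $\mathsf j/\omega\ge0$.

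For $r\ge4$ put $w=\rho u$. By (15), $\Delta\rho^{-1}Du=-i\omega w+\mathsf e$ with $\mathsf e\in L^2$. Hence
$$\mathsf j=-\omega|w|^2+\operatorname{Im}\langle\mathsf e,w\rangle .$$
The sign of $\mathsf j/\omega$ gives $|w|\le|\mathsf e|/|\omega|$. So $w\in L^2$, and then $w_x\in L^2$ by (15). By (8), Lemma 5 applies, and $u$ vanishes for large $r$.

Finally, $e^{i\omega\int_3^r h/\Delta}u$ solves the same system with $h=0$. That system is elliptic with analytic coefficients on $r>r_+$. Hence $u=0$.

Both cases contradict $u\ne0$. $\blacksquare$

**Corollary 7.** *If $U$ is admissible on $[t_1,t_2]$ and vanishes for $t$ near $t_1$, then*
$$\int_{t_1}^{t_2}\|U\|^2dt\lesssim\int_{t_1}^{t_2}\|PU\|^2dt .$$

*Proof.* First let $|a|<1$. Extend $F=PU$ to a smooth, compactly supported, admissible source with at most twice the $L^2$ norm. Extend $U$ as the forward solution.

After the source ends, $\int e$ is nonincreasing, so $\|U\|$ is bounded by (5). By (11) with $p=q=1$, $\mathcal I$ grows at most linearly. The support of $U$ lies in $r\le C(1+t)$. So, for a cutoff $\chi_T$ that passes from $1$ to $0$ on $[T,T+1]$, the $L^2$ norm of $[P,\chi_T]U$ grows at most polynomially in $T$. These qualitative bounds may depend on $a$ and $U$.

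Apply Proposition 6 to the Laplace transform of $\chi_TU$ on the line $\operatorname{Re}\lambda=\epsilon$, and use Plancherel's theorem. Let $T\to\infty$ and then $\epsilon\to0$. This proves the claim with a constant independent of $a$.

For $|a|=1$, restrict the given $U$ to $r\ge r_+(a')$, apply the inequality with $|a'|<1$, and let $a'\to a$. $\blacksquare$

## 5. The linear estimate

**Proposition 8.** *Let $|a|\le1$, $0\le k\le N$ and $p,q\in[\delta,2-\delta]$. Every admissible $U$ on $[t_1,t_2]$ satisfies*
$$\sup E^k_{p,q}+\int_{t_1}^{t_2}\mathcal B^k_{p,q}\lesssim\mathcal D:=E^k_{p,q}(t_1)+\mathcal S_{p,q}(|PU|_k).$$
*If $p\ge1$, then also $\sup\mathcal E^k\lesssim\mathcal E^k(t_1)+\mathcal D$.*

*Proof.* Put $F=PU$.

**Step 1: order zero.** We prove the estimate with $\mathcal B^\sharp_{p,q}$ in place of $\mathcal B^0_{p,q}$.

For $*\in\{H,\infty\}$, solve $PW_*=\chi_*F$ with data $\chi_*(U,U_t)(t_1)$, on $r\le r_1$ and on $r\ge R$ respectively. Impose a Dirichlet condition at $r_1$ or $R$. The data and source vanish near that boundary, so $W_*$ is smooth. It is admissible by equivariance. By (7), its energy and bulk are $\lesssim\mathcal D$.

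The remainder $V=U-\sum_*\chi_*W_*$ has data supported in $I$, and
$$PV=\Big(1-\sum_*\chi_*^2\Big)F-\sum_*[P,\chi_*]W_*$$
is supported in $I$ and equals $F$ on $\mathcal T$. Therefore
$$\mathcal I[V](t_1)+\int\|PV\|^2dt+\Big(\int\|PV\|_{L^2(\mathcal T\times\mathbb S^2)}dt\Big)^2\lesssim\mathcal D .$$

By finite propagation speed, $V$ stays supported in $[r_++d/2,R+3]$ for a fixed time $\tau>0$. On that time interval, (5), (11) and Gronwall's inequality give $\mathcal I[V]\lesssim\mathcal D$. Multiply $V$ by a time cutoff that passes from $0$ to $1$ within this interval, and apply Corollary 7. We obtain $\int_{t_1}^{t_2}\|V\|^2\lesssim\mathcal D$.

Now integrate (11) for $V$ in time. The first two errors are $\lesssim\mathcal D$. The last is $\lesssim\mathcal D^{1/2}\sup\mathcal I^{1/2}$ and is absorbed. This proves Step 1.

For $k\ge1$ we use induction on $k$. Step 1 applies to each admissible field $\partial_t^jU$ with $j\le k$.

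**Step 2: the middle region.** For any fixed $R'$, put $I'=[r_++d,R']$. We claim
$$\sup_t\int_{I'}|U|_{k+1}^2+\iint_{I'\setminus\mathcal T}|U|_{k+1}^2+\iint_{\mathcal T}|U|_k^2\le C_{R'}\mathcal D. \tag{17}$$
The spatial part of $P$ is uniformly elliptic at a fixed distance from the horizon. Induction on the number of spatial derivatives gives, for intervals $I_1\Subset I_2$ in that region,
$$\int_{I_1}|U|_{l+1}^2\lesssim\int_{I_2}\Big(\sum_{j\le l}|\partial_t^jU|_1^2+|F|_{l-1}^2\Big), \tag{18}$$
with the $F$-term omitted if $l=0$. Also
$$\sup_t\int_{I_2}|F|_{k-1}^2\lesssim\int_{I_2}|PU(t_1)|_{k-1}^2+\iint_{I_2}|F|_k^2\lesssim\mathcal D .$$
So (18) with $l=k$ and Step 1 bound the first two terms of (17).

For the third term use (18) with $l=k-1$. The only quantity not covered by Step 1 is $\iint|\nabla\partial_t^jU|^2$ near $r_0$, for $j\le k-1$. Apply (4) to $\partial_t^jU$ with $\xi_0=\xi_1=0$ and $\ell\ge0$ a cutoff supported in $\mathcal T$. By (3), the missing quantity is bounded by the energies at $t_1$ and $t_2$ plus
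$$C\iint_{\mathcal T}\big(|\partial_t^{j+1}U|^2+|\partial_t^jU|^2+|\partial_t^jF|^2\big)\lesssim\mathcal D .$$

**Step 3: the horizon.** Let $Z=y\partial_r$. For $r\le2.1$,
$$\mu P=4\partial_tZ+\mu\nu Z^2+\mu\big(\Delta_{\mathbb S^2}-m\partial_t^2\big)+\mu P_1, \tag{19}$$
where $P_1$ is of first order in $\mathcal Z$ and its coefficients have bounded $\mathcal Z$-derivatives. Note that $Z\mu=\mu/r$ and $Z\nu=2(1-\nu)$.

Consider the fields $W=\partial_t^j\Omega^\alpha Z^lU$ with $j+|\alpha|+l=k$. Write $W'\prec W$ if $W'$ has a smaller value of $2l+|\alpha|$. Commuting with (19) gives
$$|PW+\gamma ZW|\lesssim|F|_k+|U|_k+\sum_{W'\prec W}|W'|_1,\qquad \gamma=l\,(\nu/r+2-2\nu)\in[0,2N].$$
Indeed, the first term of (19) commutes exactly, and the second produces $\gamma ZW$. The other commutator terms of order $k+1$ replace one $Z$ by $\Omega^2$ or $\partial_t^2$, or one $\Omega$ by $\partial_t^2$. Each is a first derivative of some $W'\prec W$.

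Apply the second case of Lemma 2 to $\chi_HW$, in increasing order of $2l+|\alpha|$. Put all errors other than $|F|_k$ in the $g_1$ part of $\mathcal S_{p,q}$. They are controlled as follows:

- $|U|_k$, which also bounds $C_0W$ and $\gamma yKW$, by the induction on $k$;
- the fields $W'$, by the earlier applications of Lemma 2 and by (17);
- the cutoff commutators, by (17).

**Step 4: infinity.** Now take $W=\partial_t^j\Omega^\alpha\partial_r^lU$, with the same ordering. For $r\ge4$,
$$\Delta^{-1}P=\partial_r^2-\big(\rho^4\Delta^{-2}-a^2s^2\Delta^{-1}\big)\partial_t^2+\Delta'\Delta^{-1}\partial_r+\Delta^{-1}\Delta_{\mathbb S^2}+\mathcal O^{-3}\mathcal Z^{\le1}.$$
Commuting gives
$$|PW|\lesssim|F|_k+|U|_k+\sum_{W'\prec W}|\partial_tW'|+r^{-1}|U|_{k+1}.$$
Apply Lemma 3 to the fields $\chi_\infty W$ in order, and sum. The only error not treated as in Step 3 is $\iint_{r\ge R}r^{p-3}|U|_{k+1}^2$. For $R'$ large, its part in $r\ge R'$ is absorbed by the bulk. The rest is bounded by (17).

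Steps 2–4 give the first assertion. The second follows from the last claim of Lemma 3, since $E^k_{p,q}$ controls $\mathcal E^k$ on bounded $r$-intervals. $\blacksquare$

## 6. Proof of the theorem

### Reduction and bootstrap assumptions

Cutting off the data with $\chi(r/R'')$ increases $\varepsilon$ by at most a fixed factor as $R''\to\infty$. By finite propagation speed and Fatou's lemma, it suffices to treat data of bounded support.

The data satisfy
$$\mathcal E^N(0)+E^N_{2-\delta,\delta}(0)\lesssim\varepsilon^2. \tag{20}$$
To see this, use the equation to eliminate time derivatives, together with the algebra property of $H^k$ for $k\ge2$. Only the weights at infinity need attention. For $r\ge4$ the equation gives
$$\partial_t^2U=\mathcal O^0\partial_r^2U+\mathcal O^{-1}\partial_rU+\mathcal O^{-2}\big(\Omega^{\le2}U+\mathcal N\big),$$
$$(\partial_t-\partial_x)(rLU)=\mathcal O^0\mathcal Z^{\le2}U+\mathcal O^{-1}\mathcal N,$$
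and $\mathcal N$ is quadratic in $\mathfrak b$. By induction on the number of time derivatives, the first identity bounds all terms of (20) except those containing $rLU$. The second then bounds those.

Put $n=N-5$ and define
$$\Lambda_k^2(t)=\int_{r\le2.2}y^{1-\delta}|U|_{k+1}^2\,dr+\int_{\mathcal T}|U|_k^2\,dr\ \lesssim\ \mathcal B^k_{p,q},\qquad \Lambda=\Lambda_{n+1}.$$
Let $\kappa=\frac87(1-\delta)>1$ and $\varepsilon_1=C_*\varepsilon$. Assume that for $t\in[0,T]$,
$$\mathcal E^N(t)+E^n_{2-\delta,\delta}(t)\le\varepsilon_1^2,\qquad \int_t^T\Lambda^2\le\varepsilon_1^2(1+t)^{-\kappa}. \tag{21}$$
We show that if $\varepsilon_1$ is small, these bounds hold with $C\varepsilon^2$ in place of $\varepsilon_1^2$, where $C$ is independent of $C_*$ and $T$.

A dyadic decomposition in time gives
$$\int_0^T\Lambda\lesssim\varepsilon_1,\qquad \int_0^T(1+t)\Lambda^2\lesssim\varepsilon_1^2. \tag{22}$$
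Integration in $r$ gives
$$\sup_r\mu r^p|U|_k^2\lesssim E^k_{p,q},\qquad \sup_r|U|_k^2\lesssim\Big(\int|\partial_rU|_k\,dr\Big)^2\lesssim E^k_{1+\delta,1-\delta}. \tag{23}$$
In particular $\sup_r|U|_n\lesssim\varepsilon_1$. Applied to $\partial_rU$ with the weight $y^{1+\delta}$, the same argument gives
$$|\partial_rU|_{n-1}\lesssim\varepsilon_1y^{-(1+\delta)/2}\qquad(r\le2.2). \tag{24}$$

### The nonlinear terms

For $4\le k\le N$ and $k'=\min(k,n)-1$ we have
$$|V_1\cdots V_l|_k\lesssim\sum_i|V_i|_k\prod_{j\ne i}|V_j|_{k'}. \tag{25}$$
To prove this, suppose the factors receive $j_1\ge j_2\ge\cdots$ derivatives. Since $N\ge11$, we have $j_2\le k'$ and $j_3\le k'-2$. Put the third and later factors in $L^\infty(\mathbb S^2)$. Put the first two in $L^2\times L^\infty$, $L^4\times L^4$ or $L^\infty\times L^2$, according as $j_1=k$, $j_1=k-1$ or $j_1\le k-2$. Then use Sobolev embedding on $\mathbb S^2$. By the chain rule, the same bound handles coefficients that depend smoothly on $\phi$.

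Let $k\in\{n-2,n-1,n,N\}$. We apply Lemma 1(c) in three regions.

*For $r\ge4$,* (25) and Sobolev embedding in $r$ give
$$\int_{r\ge4}r^{p-1}|\mathcal N|_k^2\,dr\lesssim\mathcal E^k\,\mathcal B^k_{p,q}\lesssim\varepsilon_1^2\mathcal B^k_{p,q}. \tag{26}$$

*On $\mathcal T$,* we have $h=0$ and $\sup_{\mathcal T}|U|_n\lesssim\Lambda$. So
$$|\mathcal N|_k\lesssim\Lambda|U|_{k+1}. \tag{27}$$

*For $r\le2.2$,* write the terms containing an unweighted $\partial_rU$ as $U_t\cdot V$, where $V$ is $\partial_rU$ multiplied by its coefficient. For $k\le n$ we have $|V|_k\lesssim|\partial_rU|_k$, while
$$|V|_N\lesssim|\partial_rU|_N+|U|_N|\partial_rU|_{n-1}.$$
It follows that
$$\int_{r\le2.2}y^q|V|_k^2\,dr\lesssim E^k_{p,q} \tag{28}$$
for $k\le n$, and also for $k=N$, $p=2-\delta$, $q\in\{\frac12,2-\delta\}$. In the latter cases we used (21) and the bound $y^{q-\delta}|U|_N^2\lesssim E^N_{p,q}$ from (23).

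We claim that
$$\sup_{r\le2.2}|U_t|_n\lesssim\Lambda. \tag{29}$$
On $[2.1,2.2]$ this is Sobolev embedding. For $r\le2.1$, equation (19) gives
$$|\partial_rU_t|_n\lesssim|U|_{n+2}+|U_t|_n|\partial_rU|_n .$$
Integrate inward from $r=2.1$. We have $\int|U|_{n+2}\,dr\lesssim\Lambda$ by Cauchy–Schwarz, and $\int|\partial_rU|_n\,dr\lesssim\varepsilon_1$ by (23). The second term is therefore absorbed, which proves (29).

Combining (24), (25) and (29), for $r\le2.2$ we obtain
$$|\mathcal N|_k\lesssim\varepsilon_1|U|_{k+1}+\Lambda|V|_k+\mathbf 1_{k=N}\,g_*,\qquad g_*=\varepsilon_1y^{-(1+\delta)/2}|U_t|_N\mathbf 1_{r\le2.2}. \tag{30}$$

Now estimate $\mathcal S_{p,q}$ on $[t_1,t_2]\subset[0,T]$. Put (26) and the first term of (30) in $g_1$. Put (27) and the second term of (30) in $g_2$. Use (22) and (28) in Proposition 8, and absorb $C\varepsilon_1^2(\sup E^k_{p,q}+\int\mathcal B^k_{p,q})$. For the parameters allowed in (28), the result is
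$$\sup E^k_{p,q}+\int\mathcal B^k_{p,q}\lesssim E^k_{p,q}(t_1)+\int_{t_1}^{t_2}\Lambda^2\int_{r\le2.2}y^{1-\delta}|V|_k^2\,dr\,dt+\mathbf 1_{k=N}\,\mathcal S_{p,q}(g_*). \tag{31}$$
If $p\ge1$, then $\sup\mathcal E^k$ is bounded in the same way, after adding $\mathcal E^k(t_1)$ to the right side.

### Top order

Let $p=2-\delta$, and set
$$\mathcal X=\sup_{[0,T]}\big(\mathcal E^N+E^N_{p,p}\big)+\int_0^T\mathcal B^N_{p,p},\qquad \mathcal Y(t)=\sup_{[0,t]}E^N_{p,1/2}+\int_0^t\mathcal B^N_{p,1/2}.$$
The quantity $\mathcal X$ controls $\iint_{r\le2.2}y^{\delta-1}|U_t|_N^2$. Also $y^{-2\delta}+y^{-1/2-\delta}\lesssim y^{\delta-1}$ for $r\le2.2$.

Put $g_*$ in $g_1$ when $q=2-\delta$. When $q=\frac12$, put it in $g_2$ and use Cauchy–Schwarz in time. On $[0,t]$ this gives
$$\mathcal S_{p,p}(g_*)\lesssim\varepsilon_1^2\mathcal X,\qquad \mathcal S_{p,1/2}(g_*)\lesssim\varepsilon_1^2(1+t)\mathcal X .$$
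By (28) with $q=\frac12$, the middle term of (31) is $\lesssim\int\Lambda^2\mathcal Y$. So (20), (22) and (31) give first
$$\mathcal Y(t)\lesssim\varepsilon^2+\varepsilon_1^2(1+t)\mathcal X,$$
and then
$$\mathcal X\lesssim\varepsilon^2+\varepsilon_1^2\mathcal X+\int_0^T\Lambda^2\mathcal Y\lesssim\varepsilon^2+\varepsilon_1^2\mathcal X .$$
Hence
$$\mathcal X\lesssim\varepsilon^2. \tag{32}$$

### Decay

Write $E^k_p=E^k_{p,2-p}$ and $\mathcal B^k_p=\mathcal B^k_{p,2-p}$. The energy $E^k_p$ is increasing and log-convex in $p$. The definitions give
$$E^{k-1}_{p-1}\lesssim\mathcal B^k_p\qquad(1+\delta\le p\le2-\delta). \tag{33}$$

For $n-2\le k\le n$, (21) and (28) bound the middle term of (31) by $C\varepsilon_1^2(1+t_1)^{-1}\sup E^k_{1+\delta}$. Take $p=1+\delta$ first and absorb this term. It follows that for all $p\in[\delta,2-\delta]$,
$$\sup_{[t_1,T]}E^k_p+\int_{t_1}^T\mathcal B^k_p\lesssim E^k_p(t_1)+(1+t_1)^{-1}E^k_{1+\delta}(t_1). \tag{34}$$
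In particular,
$$\sup E^n_{2-\delta}+\int_0^T\mathcal B^n_{2-\delta}\lesssim\varepsilon^2. \tag{35}$$

Let $t\ge1$. By (33) and (35), some $t_1\in[t/2,t]$ has $E^{n-1}_{1-\delta}(t_1)\lesssim\varepsilon^2t^{-1}$. By (34) the same bound holds at time $t$. Interpolating with (35) gives
$$E^{n-1}_{1+\delta}(t)\lesssim\varepsilon^2(1+t)^{-1+2\delta}.$$
By (34) and (33) again, some $t_1\in[t/2,t]$ has $E^{n-2}_\delta(t_1)\lesssim\varepsilon^2t^{-2+2\delta}$, and (34) carries this bound to time $t$. Interpolating in $p$ and applying (34) once more, we obtain
$$E^{n-2}_p(t)+\int_t^T\mathcal B^{n-2}_p\lesssim\varepsilon^2(1+t)^{p-2+\delta},\qquad \delta\le p\le2-\delta. \tag{36}$$

### Closing the argument

Estimates (32) and (35) improve the first assumption in (21).

For the second, (32) suffices when $t\le1$. For $t\ge1$, cover $[t-1,T]\times(r_+,2.2]$ by boxes of size comparable to one in the coordinates $(t,\log y)$. On each box the weight is comparable to a constant, and $Z=\partial_{\log y}$. Apply Sobolev interpolation on each box times $\mathbb S^2$, and sum using Hölder's inequality. Do the same on $\mathcal T$. Since $n+1=\frac47(n-2)+\frac37N$, estimates (32) and (36) give
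$$\int_t^T\Lambda^2\lesssim\Big(\int_{t-1}^T\Lambda_{n-2}^2\Big)^{4/7}\Big(\int_{t-1}^T\Lambda_N^2\Big)^{3/7}\lesssim\varepsilon^2(1+t)^{-\kappa}.$$
Choose $C_*$ large and then $\varepsilon_0$ small. By continuity, (21) holds as long as the solution exists.

It remains to apply the continuation criterion, since the norms degenerate at an extremal horizon. By (23), $\mathcal Z^{\le2}U$ is uniformly bounded. For $r\le2.1$, Lemma 1(c) and (19) then express $\partial_t(\partial_rU)$ as an affine function of $\partial_rU$ with bounded coefficients. So $\partial_rU$ is bounded on finite time intervals. The $C^1$ norm of $U$ cannot blow up, and the solution is global and smooth up to the horizon.

Let $T\to\infty$. Assertion 1 is (32) and assertion 2 is (36). For assertion 3, insert (36) with $p=\delta$, $1+\delta$ and $2-\delta$ into (23), and use $H^2(\mathbb S^2)\subset L^\infty(\mathbb S^2)$. $\blacksquare$

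## References

- **[Ag]** S. Agmon, *Lower bounds for solutions of Schrödinger equations*, J. Analyse Math. 23 (1970).
- **[AAG]** Y. Angelopoulos, S. Aretakis, D. Gajic, *Nonlinear scalar perturbations of extremal Reissner–Nordström spacetimes*, arXiv:1908.00115.
- **[AU]** Y. Angelopoulos, R. Unger, *Semilinear wave equations on extremal Reissner–Nordström black holes revisited*, arXiv:2502.00210.
- **[A1]** S. Aretakis, *Decay of axisymmetric solutions of the wave equation on extreme Kerr backgrounds*, J. Funct. Anal. 263 (2012).
- **[A2]** S. Aretakis, *Horizon instability of extremal black holes*, arXiv:1206.6598.
- **[DR1]** M. Dafermos, I. Rodnianski, *The red-shift effect and radiation decay on black hole spacetimes*, Comm. Pure Appl. Math. 62 (2009); *Lectures on black holes and linear waves*, arXiv:0811.0354.
- **[DR2]** M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, arXiv:0910.4957.
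- **[DG]** S. Dain, I. Gentile de Austria, *Bounds for axially symmetric linear perturbations for the extreme Kerr black hole*, arXiv:1501.03846.
- **[GW]** E. Giorgi, J. Wan, *Physical-space estimates for axisymmetric waves on extremal Kerr spacetime*, arXiv:2212.13164.
- **[H1]** P. Hintz, *Nonlinear stability of subextremal Kerr black holes*, arXiv:2606.28253.
- **[H2]** P. Hintz, *(Non-)Linear waves on asymptotically flat spacetimes. II*, arXiv:2606.28008.
- **[IK]** A. D. Ionescu, S. Klainerman, *On the global stability of the wave-map equation in Kerr spaces with small angular momentum*, Ann. PDE 1 (2015), arXiv:1412.5679.
- **[K]** T. Kato, *Growth properties of solutions of the reduced wave equation with a variable coefficient*, Comm. Pure Appl. Math. 12 (1959).
- **[MST]** J. Metcalfe, J. Sterbenz, D. Tataru, *Local energy decay for scalar fields on time dependent non-trapping backgrounds*, Amer. J. Math. 142 (2020).
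- **[MN]** C. B. Morrey, L. Nirenberg, *On the analyticity of the solutions of linear elliptic systems of partial differential equations*, Comm. Pure Appl. Math. 10 (1957).
- **[S]** J. Stogin, *Nonlinear wave dynamics in black hole spacetimes*, arXiv:2603.14638; see also arXiv:1610.03910.
- **[Sz]** J. Szeftel, *Kerr stability in the full subextremal range*, arXiv:2609.40068.
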